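\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ww}{\mathfrak w}
\newcommand{\Eg}{E_{\rm gs}}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\ran}{\operatorname{Ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\inn}[1]{\langle #1\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{hyp}{Hypothesis}
\renewcommand{\thehyp}{\Alph{hyp}}
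\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title{One photon scattering in non-relativistic qed\\ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We express the one photon scattering matrix of an atom or molecule through boundary
values of the resolvent, for all values of the coupling constant and with no hypothesis
on these boundary values. We show that they exist at almost every energy. For smooth
ultraviolet cutoffs they exist on the energy shell, and are H\"older continuous, at every
energy below the ionization threshold. Below that threshold we also prove a limiting
absorption principle at arbitrary coupling.
\end{abstract}

\section{Introduction}

The simplest process in Rayleigh scattering is the deflection of one photon by an atom
which starts and ends in its ground state. We study it in the standard model of
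non-relativistic qed, without infrared regularization. Asymptotic photon states for this
model were constructed in \cite{FGSch,GZ}, and scattering amplitudes were expanded in the
coupling constant in \cite{BFP}. Hasler \cite[Theorem 2.5]{Ha} proved the exact formula
\begin{equation}\label{main}
\inn{a^*_{\rm out}(f)\psi,a^*_{\rm in}(h)\psi}-\inn{f,h}
=-2\pi i\iint\overline{f(K)}\,\delta(|k|-|k'|)\,T(K,K')\,h(K')\,dK'dK .
\end{equation}
Here $\psi$ is a ground state, $K=(k,\lambda)$ stands for momentum and polarization, and
$T$ involves a boundary value of the resolvent. For the spin boson model see \cite{BDH}.

The theorem of \cite{Ha} is conditional. Besides a ground state it assumes the existence of
asymptotic fields, and the existence, boundedness and continuity of the boundary values
on a set which supports $f$ and $h$. The assumptions on the boundary values are verified
there for atoms at small coupling, near excited levels obeying a golden rule condition,
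provided that the ground state is dilation analytic. The obstacle to going further is
the control of the resolvent. The limiting absorption principles for the standard model
in \cite{BFSS,FGSi,BF} need small coupling, and \cite{Sk} needs an infrared
regularization. At arbitrary coupling the closest result is that of Georgescu, G\'erard
and M{\o}ller \cite{GGM}, see also \cite{Mo}. It concerns confined systems with a
linear and more infrared regular coupling.

We remove the assumptions on asymptotic fields and boundary values, and we make no
smallness assumption. The results are stated in Section \ref{sec:model}. In Section
\ref{sec:proofs} we prove \eqref{main} for all square integrable $f$ and $h$, including
energies above the ionization threshold $\Sigma$. Section \ref{sec:lap} shows that below
$\Sigma$ the eigenvalues are locally finite and that a limiting absorption principle
holds between them. In Section \ref{sec:cont} we show that the on-shell $T$-matrix is
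continuous across the eigenvalues as well.

The proofs rest on two observations. First, by the resolvent identity the $T$-matrix at a
complex energy is close to the Poisson integral of the scattering matrix, which is a
contraction. Together with trace class theory this gives \eqref{main}. This part
adapts classical stationary scattering theory \cite{Ya}. Second, after a Fourier
transform in $|k|$ the pull-through formula is a transport equation. For a state of
nearly sharp energy, it shows that the photons near the atom have a compactness property,
and that the commutator with the generator of dilations dominates the energy of the
distant photons. This yields a Mourre estimate without perturbation theory.

Several tools are borrowed. The radial position variable and the extension to negative
frequencies go back to \cite{JP} and are used in \cite{Ge,GGM}. Photons are localized as
in \cite{DG}, and the infrared singularity is softened by the gauge transformation of
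\cite{BFS,GLL}. The generator of dilations is the conjugate operator of \cite{BFSS,FGSi},
and we follow \cite{FGSi} in using it locally below $\Sigma$.

\section{Model and Statement of Results}\label{sec:model}

The model is that of \cite{Ha}. Let $\hh=L^2(\R^3\times\Z_2)$, $\omega(k)=|k|$, and let
$\hh_\omega$ be the subspace on which $\|h\|_\omega=\|(1+\omega^{-1})^{1/2}h\|$ is finite.
On the bosonic Fock space $\FF$ over $\hh$ we put $\Hf=\dG(\omega)$ and
$\phi(h)=2^{-1/2}(a(h)+a^*(h))$. Let $\HH=\HH_{\rm at}\otimes\FF$, where $\HH_{\rm at}$
describes $N$ bosons or fermions of spin $0$ or $1/2$, with positions
$x=(x_1,\dots,x_N)$ and spin operators ${\bf s}_j$. Operators which refer to one particle
act in the unsymmetrized space. With real polarization vectors $\varepsilon(K)$, depending
only on $k/|k|$ and $\lambda$, we set
\[
G_{x_j}(K)=\frac{\kappa(k)\,\varepsilon(K)e^{-ik\cdot x_j}}{(2\pi)^{3/2}|k|^{1/2}},\qquad
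F_{x_j}=-ik\wedge G_{x_j},\qquad \Pi_j=-i\nabla_j+\phi(G_{x_j}),
\]
\[
H=\sum_{j=1}^N\big\{\Pi_j^2+\mu\,{\bf s}_j\cdot\phi(F_{x_j})\big\}+V+\Hf,\qquad\mu\in\R .
\]
The function $\kappa$ contains the coupling constant. The following standing assumptions
are taken from \cite{Ha}. The potential $V\in L^2_{\rm loc}$ is real and permutation
symmetric, and $V_-$ is infinitesimally form bounded by $-\Delta$. We have
$\omega^{-1/2}\kappa\in\hh_\omega$, and for spin $1/2$ also
$\omega^{1/2}\kappa\in\hh_\omega$. Finally, $H$ is essentially self-adjoint on the span
$\cC$ of the product vectors built from finitely many $C_c^\infty$ functions.
Let $\Eg=\inf\sigma(H)$, $L=H-\Eg$, $\RR(z)=(L-z)^{-1}$, and
\[
\Sigma=\lim_{R\to\infty}\inf\{\inn{\varphi,H\varphi}:\varphi\in\cC,\ \|\varphi\|=1,\
\varphi=0\text{ for }|x|<R\}.
\]
By \cite[Theorem 1]{Gr},
\begin{equation}\label{decay}
\|e^{\beta|x|}1_{H\le E}\|<\infty\qquad\text{if }E+\beta^2<\Sigma .
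\end{equation}

\begin{hyp}\label{A}
There is a unit vector $\psi$ with $H\psi=\Eg\psi$.
\end{hyp}

We fix such a vector; it need not be unique. With $h_t=e^{-it\omega}h$, the one photon
scattering states $a^*_{\rm out}(h)\psi=W_+h$ and $a^*_{\rm in}(h)\psi=W_-h$ are defined by
\begin{equation}\label{W}
W_\pm h=\lim_{t\to\pm\infty}e^{itL}a^*(h_t)\psi .
\end{equation}
Put
\[
D_1(K)=\sum_j\Big\{\sqrt2\,\overline{G_{x_j}(K)}\cdot\Pi_j
+\frac{\mu}{\sqrt2}\,{\bf s}_j\cdot\overline{F_{x_j}(K)}\Big\},\quad
D_2(K,K')=\sum_j\overline{G_{x_j}(K)}\cdot G_{x_j}(K'),
\]
and for $k,k'\ne0$ and $\eta>0$,
\begin{align*}
T^0(K,K')&=\inn{D_2(K,K')\psi,\psi}-\inn{\RR(-|k'|)D_1(K')^*\psi,D_1(K)^*\psi},\\
T_\eta(K,K')&=T^0(K,K')-\inn{D_1(K)\psi,\RR(|k'|+i\eta)D_1(K')\psi}.
\end{align*}
The $T$-matrix of \cite{Ha} is $T(K,K')=\lim_{\eta\downarrow0}T_\eta(K,K')$.

Let $\kk=L^2(S^2\times\Z_2)$. We identify $e\in\kk$ with the tangential vector field
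$\sum_\lambda e(\cdot,\lambda)\varepsilon(\cdot,\lambda)$, and smoothness of $e$ always
refers to this field. We write $\hh=L^2(\R_+;\kk)$ by means of
$g(r)(\vartheta,\lambda)=r\,g(r\vartheta,\lambda)$, and we put
$\kappa_r(\vartheta)=\kappa(r\vartheta)$. Let $T_\eta(r)$ be the operator on $\kk$ with
kernel $r^2T_\eta(r\vartheta,\lambda,r\vartheta',\lambda')$. It is Hilbert--Schmidt if
$\kappa_r\in L^2$, and so for almost all $r$.

\begin{theorem}\label{thm1}
Suppose that Hypothesis \ref{A} and at least one of the following conditions hold:
\begin{itemize}
\item[(a)] $|x|^2\psi\in\HH$;
\item[(b)] $\kappa_r$ is continuous on $S^2$ for every $r>0$.
\end{itemize}
Then the limits \eqref{W} exist on $\hh_\omega$ and extend to isometries on $\hh$. There
are operators $T(r)$ on $\kk$ with $\|1-2\pi iT(r)\|\le1$ such that
\begin{equation}\label{main2}
\inn{W_+f,W_-h}-\inn{f,h}=-2\pi i\int_0^\infty\inn{f(r),T(r)h(r)}\,dr
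\qquad\text{for all }f,h\in\hh,
\end{equation}
and the following holds for almost every $r>0$.

In case (a), $T(K,K')$ exists for all $K,K'$ with $k\neq0$ and $|k'|=r$, and
$T_\eta(r)\to T(r)$ in Hilbert--Schmidt norm. Thus \eqref{main}, read as an iterated
integral, holds for all $f,h\in\hh$.

In case (b), $\inn{e,T_\eta(r)e'}\to\inn{e,T(r)e'}$ for all $e,e'$ in the dense subspace
$\mathfrak d_r$ of those $e\in\kk$ for which $\overline{\kappa_r}e$ is smooth with compact
support in $\{\kappa_r\ne0\}$.
\end{theorem}

\begin{remark}
Condition (b) holds if $\kappa$ is continuous or radial, for instance for a sharp cutoff.
Then the existence of a ground state is the only hypothesis. Condition (a) holds for
every $\kappa$ if $\Eg<\Sigma$, by \eqref{decay}.
\end{remark}

For statements at every energy we need some regularity of the cutoff.

\begin{hyp}\label{B}
We have $\Eg<\Sigma$, and
$|\partial^\alpha\kappa(k)|\le C_{\alpha,l}|k|^{-|\alpha|}\inn{k}^{-l}$ for $k\neq0$ and all
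$\alpha,l$.
\end{hyp}

This admits all Schwartz functions and the analytic cutoffs of \cite[Section 4]{Ha},
whatever their size. For the inequality $\Eg<\Sigma$ and the existence of ground states
of atoms and molecules at arbitrary coupling see \cite{GLL,LL,Gr}. For confining
potentials $\Sigma=\infty$.

\begin{theorem}\label{thm2}
Suppose that Hypotheses \ref{A} and \ref{B} hold.
\begin{itemize}
\item[(i)] $\|T_\eta(r)\|$ is bounded for $0<\eta\le1$ and $r$ in any compact subset of
$(0,\infty)$.
\item[(ii)] The limit $T(r\vartheta,\lambda,r\vartheta',\lambda')$ exists for every
$r\in(0,\Sigma-\Eg)$ and all directions and polarizations. On compact subintervals the
convergence is uniform, and the limit is H\"older continuous in $r$, uniformly in the
other variables.
\item[(iii)] Let $O$ be the set of $k$ such that $0<|k|<\Sigma-\Eg$ and $\Eg+|k|$ is not an
eigenvalue of $H$. Then $T_\eta(K,K')$ converges uniformly for $k,k'$ in compact subsets
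of $O$, and the limit is locally bounded and $C^\infty$ in $(|k|,|k'|)$. In particular
Hypotheses 3 and 4 of \cite{Ha} hold on $O$.
\end{itemize}
\end{theorem}

Part (iii) comes from the following spectral result. Let
$(d_\theta g)(s)=e^{\theta/2}g(e^\theta s)$ on $L^2(\R_+;\kk)$, and define $\cA$ by
$\Gamma(d_\theta)=e^{-i\theta\cA}$.

\begin{theorem}\label{thm3}
Suppose that Hypothesis \ref{B} holds. For every $E_0<\Sigma$ the operator $H$ has finitely
many eigenvalues in $(-\infty,E_0]$, counted with multiplicity. If $n\ge0$ is an integer
and $\alpha>n+1/2$, then
\[
\lim_{\eta\downarrow0}\ \inn{\cA}^{-\alpha}(H-E\mp i\eta)^{-1}\inn{\cA}^{-\alpha}
\]
exists in norm, locally uniformly for $E\in(\Eg,\Sigma)\setminus\sigma_{\rm pp}(H)$, and is
of class $C^n$ in $E$. In particular $H$ has no singular continuous spectrum below
$\Sigma$.
\end{theorem}

\begin{remark}
Two questions are left open. For $r\ge\Sigma-\Eg$ we prove boundedness of $T_\eta(r)$ at
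every energy, but convergence only almost everywhere. Also, Theorem \ref{thm1} does not
cover the case in which (a) and (b) both fail, a case which the conditional theorem of
\cite{Ha} formally allows. There Lemma \ref{poisson} still gives an averaged form of
\eqref{main} whenever the limits \eqref{W} exist.
\end{remark}

\section{Proof of the Scattering Formula}\label{sec:proofs}

Let $\QQ$ be the form domain of $H$ and $\QQ_*$ its dual. The norm of $\QQ$ is equivalent
to the form norm of $-\Delta+V_++\Hf$, see the proof of \cite[Lemma A.2]{Ha}. We use
$\|a^\#(h)(\Hf+1)^{-1/2}\|\le C\|h\|_\omega$ without comment. For $p\in\Z$ let
$\HH^p=\inn{x}^{-p}\HH$, and define $\QQ^p$ and $\QQ^p_*$ likewise. For $p\geq 1$ the
commutator of $H$ with $w_\epsilon=\inn{x}^p(1+\epsilon\inn{x})^{-p}$ is bounded from
$\QQ^{p-1}$ to $\QQ_*$, uniformly in $\epsilon$. By induction and duality, for bounded $z$,
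\begin{equation}\label{weights}
\|\RR(z)\|_{\QQ^p_*\to\QQ^p}\le C_p|\operatorname{Im}z|^{-|p|-1}.
\end{equation}

We write $au$ for the function $K\mapsto a(K)u$, so that
$\|\omega^{1/2}au\|=\|\Hf^{1/2}u\|$. On $\cC$ we have
$[H,a^*(h)]=a^*(\omega h)+\int h(K)D_1(K)dK$. Testing against a countable core in $\cC$
gives the pull-through formula: if $u\in D(H)$ and $Hu\in\QQ$, then for almost all $K$ we
have $a(K)u\in D(H)$ and
\begin{equation}\label{pull}
(H+|k|)a(K)u=a(K)Hu-D_1(K)^*u .
\end{equation}

Fix a compact interval $\Delta\subset(0,\infty)$ and define bounded operators from
$L^2(\Delta;\kk)$ to $\HH$ by
\[
Jh=a^*(h)\psi,\qquad Yh=\int h(K)D_1(K)\psi\,dK .
\]
Then
\begin{equation}\label{LJ}
LJ=J\omega+Y,\qquad \inn{Yf,Jh}=\iint\overline{f(K)}\,T^0(K,K')\,h(K')\,dK'dK .
\end{equation}
The first identity, including $\ran J\subset D(L)$, follows by testing against $\cC$. The
second follows from $[a(K'),D_1(K)]=D_2(K,K')$ and from \eqref{pull} with $u=\psi$.

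Suppose that the limits \eqref{W} exist. We have $\|Jh_t\|^2=\|h\|^2+\|a(h_t)\psi\|^2$, and
the last term tends to zero by the Riemann--Lebesgue lemma. So $W_\pm$ are isometries, and
they intertwine $\omega$ with $L$. Hence $S=W_+^*W_-$ commutes with $\omega$ and acts
fibrewise by contractions $S(r)$ on $\kk$.

For $z=r+i\eta$ with $\eta>0$ put $c=(\eta/\pi)^{1/2}$ and
\begin{gather*}
P_z=c^2|\omega-z|^{-2},\qquad g^+=c(\omega-z)^{-1}g,\qquad g^-=c(\omega-\bar z)^{-1}g,\\
\epsilon_z(g)=\|(J-W_+)g^+\|+\|(J-W_-)g^-\| .
\end{gather*}
Since $P_z$ is the Poisson kernel, $\|g^\pm\|\le\sup_s\|g(s)\|$. Moreover,
\begin{equation}\label{gpm}
g^+=ic\int_0^\infty e^{izt}g_t\,dt,\qquad g^-=-ic\int_{-\infty}^0e^{i\bar zt}g_t\,dt .
\end{equation}

\begin{lemma}\label{poisson}
Suppose that the limits \eqref{W} exist. Let $f,h\in L^2(\Delta;\kk)$ with
$\|f(s)\|\le1$ and $\|h(s)\|\le1$. Then $\|\RR(z)YP_zf\|\le C\eta^{-1/2}$ and
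\begin{equation}\label{poi}
\big|\inn{f,P_z(S-1)h}+2\pi i\inn{YP_zf,(J-\RR(z)Y)P_zh}\big|
\le C\big(\epsilon_z(f)+\epsilon_z(h)\big).
\end{equation}
Moreover $\int\epsilon_{r+i\eta}(f)^2dr\to0$ as $\eta\downarrow0$.
\end{lemma}

\begin{proof}
By \eqref{LJ} we have $J-\RR(z)Y=\RR(z)J(\omega-z)$, and the same with $\bar z$. Also
$f^+-f^-=2\pi icP_zf=2i\eta(\omega-\bar z)^{-1}f^+$. Therefore
$(J-\RR(z)Y)P_zh=c\RR(z)Jh^-$, and the second term in \eqref{poi} equals $-\inn{v,Jh^-}$,
where
\[
v=2\pi ic\,\RR(\bar z)YP_zf=J(f^+-f^-)-2i\eta\RR(\bar z)Jf^+ .
\]
In particular $\|v\|\le4\|J\|$, which is the first bound. Replacing $Jf^\pm$ by
$W_\pm f^\pm$ changes $v$ by at most $3\epsilon_z(f)$. By the intertwining relation the
result is
\[
W_+f^+-W_-f^--W_+(f^+-f^-)=(W_+-W_-)f^- .
\]
Since $\inn{(W_+-W_-)f^-,W_-h^-}=\inn{f,P_z(S-1)h}$, we obtain \eqref{poi}. Finally, by
\eqref{gpm} and Plancherel's theorem,
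\[
\int\|(J-W_+)f^+\|^2dr=2\eta\int_0^\infty e^{-2\eta t}\|e^{itL}Jf_t-W_+f\|^2dt\to0 ,
\]
and similarly for $f^-$.
\end{proof}

Let $D_1^0$ be $D_1$ with the explicit factor $\overline{\kappa(k)}$ omitted, and put
\[
\mathcal V(s)w=s\sum_\lambda\int_{S^2}w(\vartheta,\lambda)D_1^0(s\vartheta,\lambda)\psi\,d\vartheta,
\qquad\text{so that}\quad Yg=\int\mathcal V(s)\overline{\kappa_s}g(s)\,ds .
\]
In case (a) let $\ww=L^1(S^2\times\Z_2)$. In case (b) let $\ww$ be the Sobolev space of
tangential fields of a sufficiently large order.

\begin{lemma}\label{nuclear}
Under the assumptions of Theorem \ref{thm1} there are $\varphi_n\in\HH$ with
$\sum\|\varphi_n\|<\infty$, and functionals $\beta_n(s)$ on $\ww$ of norm at most one,
continuous in $s\in\Delta$, such that $\mathcal V(s)w=\sum_n(\beta_n(s)w)\varphi_n$. In case
(a), each $D_1^0(K)\psi$ with $|k|\in\Delta$ is a series in the $\varphi_n$ with uniformly
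bounded coefficients.
\end{lemma}

\begin{proof}
A Hilbert space valued function of Sobolev class $H^l$ on a $d$-dimensional torus has an
absolutely convergent Fourier series if $l>d/2$, by Cauchy--Schwarz.

In case (a), $\psi=-i\RR(i)\psi\in\QQ^2$ by \eqref{weights}. So the functions
$k\mapsto e^{ik\cdot x_j}\Pi_j\psi$ and $k\mapsto e^{ik\cdot x_j}{\bf s}_j\psi$ are $C^2$. We
cut them off outside a large ball and expand them in Fourier series. The remaining factors
in $D_1^0(K)$ are scalar and bounded for $|k|\in\Delta$.

In case (b), an integration by parts in the polar angle gives
$|\int e^{i\vartheta\cdot x_j}w(\vartheta)d\vartheta|\le C\|w\|_{C^1}\inn{x_j}^{-1}$. Hence
$\partial_s\int e^{is\vartheta\cdot x_j}w(\vartheta)d\vartheta$ is bounded by $C\|w\|_{C^1}$,
uniformly in $x_j$ and $s\in\Delta$. So $s\mapsto\mathcal V(s)w$ has Lipschitz norm at most
$C\|w\|_{C^1}$, and after periodic extension the norms of its Fourier coefficients have sum
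at most $C\|w\|_{C^1}$. Apply this to the vector spherical harmonics. Their $C^1$ norms grow
polynomially, so the expansion of $w\in\ww$ in this basis gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Call $g\in L^2(\Delta;\kk)$ admissible if $\|g(s)\|+\|\overline{\kappa_s}g(s)\|_\ww$ is
bounded. In case (a) put $\mathfrak d_r=\kk$.

\smallskip\noindent\underline{Step 1:} There are countably many admissible $g_l$ such that,
for almost every $r\in\Delta$, the $g_l(r)$ are dense in $\mathfrak d_r$ for the norm
$\|e\|+\|\overline{\kappa_r}e\|_\ww$.

Let $e$ run through a countable dense subset of $\kk$, and $n$ through the positive
integers. In case (a) take $g(s)=e$ on $\{s:\|\kappa_s\|_{L^2}\le n\}$ and zero elsewhere. In
case (b) take $g(s)=1_{\kappa_s=0}\,e+w/\overline{\kappa_s}$ on
$\{s:|\kappa_s|\ge1/n\text{ on }\operatorname{supp}w\}$ and zero elsewhere. Here, for each
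finite union of closed caps from a countable base, $w$ runs through a countable dense set
of smooth fields supported in that union.

\smallskip\noindent\underline{Step 2:} The limits \eqref{W} exist.

For admissible $g$ define $J_g:L^2(\Delta)\to\HH$ by $J_g\alpha=J\alpha(\omega)g$. By
\eqref{LJ} and Lemma \ref{nuclear},
\[
(LJ_g-J_g\omega)\alpha=\sum_n\varphi_n\int\alpha(s)\,\beta_n(s)\overline{\kappa_s}g(s)\,ds ,
\]
which is a trace class operator. By Theorem \ref{classical}(a), the limits exist on all
$\alpha(\omega)g$. As $\Delta$ varies these vectors span a dense subspace of $\hh_\omega$, by
Step 1. The bound $\|a^*(h_t)\psi\|\le C\|h\|_\omega$ completes the step. Now \eqref{main2}
holds with $T(r):=(1-S(r))/2\pi i$.

\smallskip\noindent\underline{Step 3:} Existence of the boundary values.

Define the Hilbert--Schmidt operator $Z:\ell^2\to\HH$ by mapping the $n$-th basis vector to
$\|\varphi_n\|^{-1/2}\varphi_n$. Then $\mathcal V(s)=Zb(s)$ with uniformly bounded
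$b(s):\ww\to\ell^2$. By Theorem \ref{classical}(b), $Z^*\RR(r+i\eta)Z$ converges in norm for
almost every $r$. For such $r$ the limit $t_r(e,e')=\lim_\eta\inn{e,T_\eta(r)e'}$ exists on
$\mathfrak d_r$ and is continuous in the norm of Step 1. In case (a), $T_\eta(K,K')$ converges
for $|k|\in\Delta$ and $|k'|=r$, and it is bounded by $C_r|\kappa(k)\kappa(k')|$. Dominated
convergence gives convergence in Hilbert--Schmidt norm.

\smallskip\noindent\underline{Step 4:} Identification of the limit.

Let $f,h$ be among the $g_l$. By Lemma \ref{poisson}, the right side of \eqref{poi} tends to
zero for almost every $r$ along some sequence $\eta\downarrow0$. On the left side we use that
Poisson integrals converge at Lebesgue points. The first term tends to
$\inn{f(r),(S(r)-1)h(r)}$. The vector $YP_zf$ is the image under $Z$ of the Poisson integral
of the bounded $\ell^2$-valued function $b(s)\overline{\kappa_s}f(s)$. So the term with the
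resolvent tends to the corresponding term of $t_r(f(r),h(r))$. Finally $T^0(K,K')$ is
$\kappa(k)\overline{\kappa(k')}$ times a bounded function which is continuous in
$(|k|,|k'|)\in\Delta^2$, uniformly in the other variables. So by \eqref{LJ},
$\inn{YP_zf,JP_zh}$ tends to the remaining term of $t_r(f(r),h(r))$ at common Lebesgue points
of the $L^1$-valued functions $\overline{\kappa_s}f(s)$ and $\overline{\kappa_s}h(s)$.

Thus $t_r(f(r),h(r))=\inn{f(r),T(r)h(r)}$ almost everywhere. By Step 1 this extends to
$\mathfrak d_r$. Exhausting $(0,\infty)$ by intervals $\Delta$ ends the proof.
\end{proof}

The next lemma contains Theorem \ref{thm2}(i).

\begin{lemma}\label{uniform}
Suppose that Hypotheses \ref{A} and \ref{B} hold. Let $\chi_0\in C_c^\infty((0,\infty);[0,1])$
be equal to one near a compact interval $\Delta_0$. For $z=r+i\eta$ with $r\in\Delta_0$ and
$0<\eta\le1$,
\[
\Big\|1-2\pi iT_\eta(r)-\int P_z(s)\chi_0(s)^2S(s)\,ds\Big\|\le C\eta^{1/2}.
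\]
Moreover $\epsilon_z(\chi_0e)\le C\eta^{1/2}$ for all unit vectors $e\in\kk$.
\end{lemma}

\begin{proof}
Let $g=\chi_0e$. By \eqref{decay} and \eqref{weights}, $\psi\in\QQ^p$ for all $p$. So
$v(s)=\mathcal V(s)\overline{\kappa_s}g(s)$ is smooth and compactly supported, with bounds
independent of $e$. Hence $Yg_t=\int e^{-ist}v(s)ds=O(\inn{t}^{-3})$. Since
$\partial_te^{itL}Jg_t=ie^{itL}Yg_t$, we get $\|(J-W_\pm)g_t\|\le C\inn{t}^{-2}$ for
$\pm t\ge0$, and \eqref{gpm} gives the bound on $\epsilon_z$.

Now use \eqref{poi} for two such functions. We have $YP_zg=v(r)+O(\eta)$ and
$\|\RR(z)YP_zg\|\le C\eta^{-1/2}$. Replacing $YP_zg$ by $v(r)$ on both sides of the resolvent
therefore costs $O(\eta^{1/2})$. The kernel $T^0$ is locally Lipschitz in $(|k|,|k'|)$, so
removing the Poisson averages from it costs no more. Finally
$\int P_z\chi_0^2\,ds=1+O(\eta)$.
\end{proof}

\section{Verification of the Limiting Absorption Principle}\label{sec:lap}

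From now on we assume Hypothesis \ref{B}. Fix $E_0\in(\Eg,\Sigma)$ and let
$\HH_<=\ran1_{H\le E_0}$. By \eqref{decay} and \eqref{weights}, all the norms of the spaces
$\QQ^p$ are bounded by multiples of $\|\cdot\|$ on $\HH_<$. Constants may depend on $E_0$.

We extend functions of $s=|k|$ by zero to $s<0$ and write
$\hat\xi(y)=(2\pi)^{-1/2}\int e^{isy}\xi(s)ds$. Functions of $y$ act as Fourier multipliers.
Since $\widehat{g_t}(y)=\hat g(y-t)$, incoming photons have $y<0$ and outgoing photons have
$y>0$.

\begin{lemma}\label{transport}
Let $M$ be self-adjoint in a Hilbert space $\mathcal X$. Let
$\zeta,\gamma\in L^2(\R;\mathcal X)$ and $\varrho\in H^1(\R;\mathcal X)$ satisfy
$(M+s)\zeta(s)=\gamma(s)-\varrho(s)$ almost everywhere. Then for all $y$ and all $R>0$,
\begin{align}
\|\hat\zeta(y)\|&\le\int_{|y'|\ge|y|}\|\hat\varrho(y')\|dy'+2(\|\zeta\|\|\gamma\|)^{1/2},
\label{tr1}\\
\|\zeta\|^2+2\re\inn{\zeta,\varrho'}&\ge\tfrac12\|1_{|y|>R}\hat\zeta\|^2
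-2\|1_{|y|>R}\,y\hat\varrho\|^2-2R\|\zeta\|\|\gamma\| .\label{tr2}
\end{align}
\end{lemma}

\begin{proof}
The unitary map $\zeta\mapsto e^{iyM}\hat\zeta(y)$ transforms $e^{it(M+s)}$ into translation
by $t$. So $e^{iyM}\hat\zeta(y)$ is of class $H^1$, with derivative
$ie^{iyM}(\hat\gamma-\hat\varrho)$. Let $y\ge0$ and $l>0$. At some point of $[y,y+l]$ we have
$\|\hat\zeta\|\le l^{-1/2}\|\zeta\|$. Integrating from that point gives
\[
\|\hat\zeta(y)\|\le l^{-1/2}\|\zeta\|+l^{1/2}\|\gamma\|+\int_y^\infty\|\hat\varrho(y')\|dy' .
\]
Optimizing in $l$ gives \eqref{tr1}. The case $y<0$ is symmetric.

Next, $\partial_y\|\hat\zeta(y)\|^2=2\re\inn{\hat\zeta,i\hat\gamma-i\hat\varrho}_{\mathcal X}$.
Multiply by $w(y)=\max(-R,\min(y,R))$ and integrate by parts. Since
$\widehat{\varrho'}=-iy\hat\varrho$, this yields
\[
\|\zeta\|^2+2\re\inn{\zeta,\varrho'}=\|1_{|y|>R}\hat\zeta\|^2
-2\re\inn{\hat\zeta,i(y-w)\hat\varrho}-2\re\inn{\hat\zeta,iw\hat\gamma}.
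\]
Now \eqref{tr2} follows from $|y-w|\le|y|1_{|y|>R}$ and $|w|\le R$.
\end{proof}

Let $X=\sum_jx_j$ and $\tilde a(K)=a(K)+i2^{-1/2}G_0(K)\cdot X$. Since
$[H,X]=-2i\sum_j\Pi_j$, formula \eqref{pull} gives, for $u\in\HH_<$,
\begin{align}
(H+\omega)\tilde au&=\tilde aHu-\rho u,\label{pull2}\\
\rho(K)&=\sum_j\Big\{\sqrt2(G_{x_j}-G_0)\cdot\Pi_j+\frac{\mu}{\sqrt2}{\bf s}_j\cdot F_{x_j}
-\frac{i\omega}{\sqrt2}G_0\cdot x_j\Big\}(K).\nonumber
\end{align}
Let $\kk^1$ be the space of tangential fields of class $H^1$, which is compactly embedded in
$\kk$. We have $|e^{-ik\cdot x_j}-1|\le|k||x_j|$. So Hypothesis \ref{B} gives, for unit vectors
$u\in\HH_<$ and all $n,l$, in the norm of $\kk^1\otimes\HH$,
\begin{equation}\label{symbol}
\|(s\partial_s)^n(\rho u)(s)\|\le Cs^{3/2}\inn{s}^{-l},\qquad
\|(s\partial_s)^n(\omega^{1/2}D_1^*u)(s)\|\le Cs\inn{s}^{-l}.
\end{equation}

Fix $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$. For $R\ge1$ and
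$0<\sigma\le1$ let $\chi_R=\chi(y/R)$ and $m_\sigma=1_{s>0}(1-\chi(s/\sigma))$. We shall use the
elementary bounds
\begin{equation}\label{elem}
\|1_{0<s<\delta}1_{|y|\le R}\|\le(\delta R)^{1/2},\qquad
\|[F(s),\chi_R]\|\le CR^{-1}\|F'\|_\infty .
\end{equation}
The first is a Hilbert--Schmidt estimate on $L^2(\R)$. For the second, write $\chi_R$ as a
convolution in $s$. By \eqref{symbol}, $m_\sigma\rho u$ and its second derivative are bounded
in $L^1$, uniformly in $\sigma$. Similarly $m_\sigma G_{x_j}$ and its first derivative have $L^1$
norm at most $C\inn{x}$. Thus
\begin{equation}\label{ft}
\|(m_\sigma\rho u)^\wedge(y)\|\le C\inn{y}^{-2}\|u\|,\qquad
\|(m_\sigma G_{x_j})^\wedge(y)\|\le C\inn{x}\inn{y}^{-1}.
\end{equation}
The second bound also holds for $F_{x_j}$. The first bound, and the second at $x_j=0$, hold with
$\kk^1$ in place of $\kk$.

Let $\UU_R$ be the set of $u$ with $\|u\|\le1$ and $u=1_I(H)u$ for some interval
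$I\subset[\Eg,E_0]$ of length $|I|\le R^{-3}$. Tight sequences are defined in Appendix
\ref{app:fa}.

\begin{lemma}\label{cloud}
\begin{itemize}
\item[(a)] For $u\in\UU_R$ and $\sigma=R^{-1/2}$, the vector $\xi=\chi_Rm_\sigma au$ satisfies
$\|\hat\xi(y)\|\le C\inn{y}^{-1}$. Every sequence of such vectors with $R\to\infty$ is tight in
$L^2(\R;\kk)\otimes\HH$.
\item[(b)] The eigenvectors of $H$ in $\HH_<$ span a finite dimensional space. If $u$ is a
normalized eigenvector in $\HH_<$, then $au\in\hh\otimes\HH$ and
$\|\widehat{au}(y)\|\le C\inn{y}^{-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u=1_I(H)u\in\HH_<$ with $\|u\|\le1$, let $E\in I$, and let $B$ be a projection in $\kk$.
By \eqref{pull2} we may apply \eqref{tr1} with $M=H-E$ and
\[
\zeta=Bm_\sigma\tilde au,\qquad\gamma=Bm_\sigma\tilde a(H-E)u,\qquad\varrho=Bm_\sigma\rho u .
\]
The bound on the field energy gives $\|\zeta\|\le C\sigma^{-1/2}$ and
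$\|\gamma\|\le C\sigma^{-1/2}|I|$. Using \eqref{ft}, also to pass from $\tilde a$ to $a$, we find
\begin{equation}\label{cl}
\|B(m_\sigma au)^\wedge(y)\|\le C\|B\|_{\kk^1\to\kk}\inn{y}^{-1}+C(|I|/\sigma)^{1/2}.
\end{equation}
Furthermore \eqref{pull} and $L\ge0$ give $|k|\|a(K)u\|\le\|a(K)Lu\|+\|D_1(K)^*u\|$. So
$\omega^{3/2}au$ is bounded, and hence so is $\omega au$.

(a) For $|y|\le2R$ the last term of \eqref{cl} is at most $CR^{-1/4}\inn{y}^{-1}$. With $B=1$
this gives the pointwise bound. By \eqref{elem}, $\|s\xi\|\le C$. Choose finite rank
projections $B_n$ with $\|1-B_n\|_{\kk^1\to\kk}\to0$. The operator
$B_n1_{|s|\le n}1_{|y|\le n}$ is compact on $L^2(\R;\kk)$, and it changes $\xi$ by at most
$C(\|1-B_n\|_{\kk^1\to\kk}+R^{-1/4}+n^{-1/2})$. This proves tightness.

(b) For an eigenvector we may take $|I|=0$ and let $\sigma\downarrow0$ in \eqref{cl}. This gives
the bound. As in (a), $(au_n)$ is tight for every sequence of normalized eigenvectors
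$u_n\in\HH_<$. By Lemma \ref{tight} such a sequence is relatively compact, so it cannot be
orthonormal.
\end{proof}

For $u\in\HH_<$ define
\begin{equation}\label{q}
q(u)=\|\zeta\|^2+2\re\inn{\zeta,\varrho'},\qquad\zeta=\omega^{1/2}au,\quad
\varrho=\omega^{1/2}D_1^*u .
\end{equation}
By Lemma \ref{smooth}, this is the quadratic form of $i[H,\cA]$.

\begin{proposition}[Mourre estimate]\label{mourre}
If $E\in(\Eg,E_0)$ is not an eigenvalue of $H$, then there are an open interval $I\ni E$ and
$c_0>0$ such that $q(u)\ge c_0\|u\|^2$ on $\ran1_I(H)$.
\end{proposition}

\begin{proof}
Suppose not. Then for every large integer $R$ there is a unit vector $u_R$ with spectral
support in $[E-R^{-3}/2,E+R^{-3}/2]$ and $q(u_R)\le1/R$. Put $\sigma=R^{-1/2}$.

\smallskip\noindent\underline{Step 1:} The sequence $1_{\omega\ge2\sigma}au_R$ is tight, and
$\|1_{\omega<2\sigma}\omega^{1/2}au_R\|\to0$.

Let $\zeta,\varrho$ be as in \eqref{q} with $u=u_R$, and let $1\le R'\le R$. Split $\varrho'$
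by means of $m_{1/R'}$. By \eqref{symbol}, one part has norm $O(R'^{-1/2})$ and the other has a
derivative of norm $O(R'^{1/2})$. Hence $\|1_{|y|>R'}\,y\hat\varrho\|^2\le C/R'$. By
\eqref{pull}, Lemma \ref{transport} applies with $M=H-E$ and
$\gamma=\omega^{1/2}a(H-E)u_R=O(R^{-3})$. So \eqref{tr2} gives
\begin{equation}\label{far}
\|1_{|y|>R'}\hat\zeta\|^2\le C/R' .
\end{equation}
With $R'=R^{1/4}$ and \eqref{elem} this yields $\|1_{\omega<2\sigma}\zeta\|\le CR^{-1/8}$. With
$R'=R$, and \eqref{elem} for $F=m_\sigma s^{-1/2}$, it yields
\[
\|(1-\chi_R)m_\sigma au_R\|\le C\sigma^{-1/2}R^{-1/2}+C\sigma^{-3/2}R^{-1}\to0 .
\]
By Lemma \ref{cloud}(a) the sequence $m_\sigma au_R$ is tight. It stays tight after
multiplication by the strongly convergent sequence $1_{s\ge2\sigma}$.

\smallskip\noindent\underline{Step 2:} We split off the soft photons.

Let $U_R:\HH\to\HH\otimes\FF$ be the canonical isometry which moves the photons with
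$\omega<2\sigma$ into the second factor, and let $w_R=U_Ru_R$. Annihilation in the first factor
gives $aw_R=U_R1_{\omega\ge2\sigma}au_R$. So $(w_R)$ is tight, by Step 1 and Lemma \ref{tight}.

Let $H_R$ be the Hamiltonian with cutoff function $\kappa1_{\omega\ge2\sigma}$. The $\hh_\omega$
norms of $1_{\omega<2\sigma}G_{x_j}$ and $1_{\omega<2\sigma}F_{x_j}$ tend to zero uniformly in
$x$. Hence $\|H_R-H\|_{\QQ\to\QQ_*}\to0$, and $H_R\to H$ in the norm resolvent sense. The map
$U_R$ intertwines $H_R$ with $H_R\otimes1+1\otimes\Hf$. By Step 1,
$\|(1\otimes\Hf^{1/2})w_R\|\to0$. Since $|(t+t'+i)^{-1}-(t+i)^{-1}|^2\le2t'$ for $t\in\R$ and
$t'\ge0$, these facts give
\[
\big(((H+i)^{-1}-(E+i)^{-1})\otimes1\big)w_R\to0 .
\]
Thus $\|(1_{|H-E|\le\epsilon}\otimes1)w_R\|\to1$ for every $\epsilon>0$. But $E$ is not an
eigenvalue, so $1_{|H-E|\le\epsilon}\to0$ strongly as $\epsilon\downarrow0$. By tightness this
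convergence is uniform on the sequence $(w_R)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The claim about eigenvalues is Lemma \ref{cloud}(b). Let $E\in(\Eg,E_0)$ not be an eigenvalue,
and let $E_0<E_1<\Sigma$. Choose a real $f\in C_c^\infty((-\infty,\Sigma))$ which is
nondecreasing on $[\Eg,\infty)$ and equals $t-E_1$ on $[\Eg-1,E_0]$. For a small interval
$I\ni E$ we have $1_{I-E_1}(f(H))=1_I(H)$. By Lemma \ref{smooth} and Proposition \ref{mourre},
Theorem \ref{classical}(c) applies to $f(H)$ on $I-E_1$. The difference
$(H-z)^{-1}-(f(H)+E_1-z)^{-1}$ vanishes on $\HH_<$, and on $\HH_<^\perp$ it is analytic for
$\re z<E_0$. This gives the limits. They imply absolute continuity of the spectrum in
$(\Eg,\Sigma)$ outside a countable set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(iii)]
By Lemma \ref{gs}, $s\mapsto\inn{\cA}^nD_1(s\vartheta,\lambda)\psi$ is smooth on $(0,\infty)$
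for every $n$, with bounds uniform in $(\vartheta,\lambda)$. So Theorem \ref{thm3} gives the
claim for $T_\eta-T^0$. The kernel $T^0$ involves the resolvent only at negative points, and it
is smooth in $(|k|,|k'|)$ because $\psi\in\QQ^p$ for all $p$.
\end{proof}

\section{Continuity across the Eigenvalues}\label{sec:cont}

Proposition \ref{mourre} says nothing at an eigenvalue. To prove Theorem \ref{thm2}(ii) we
estimate the gradient of the Poisson integral of $S$ directly. For $R\ge1$ put
\[
j_R=m_\sigma\chi_Rm_\sigma\quad\text{with }\sigma=R^{-1/2},\qquad\Gamma_R=\Gamma(j_R).
\]
On $\hh$ we have $0\le j_R\le1$, and $j_R\to1$ strongly. Let $\mathsf p=1_{|y|\le R_1}$ with
$1\le R_1\le R$. Then
$(1_{s>0}-j_R)\mathsf p=(1_{s>0}-m_\sigma^2)\mathsf p+m_\sigma[m_\sigma,\chi_R]\mathsf p$, so
\eqref{elem} gives
\begin{equation}\label{jp}
\|(1_{s>0}-j_R)\mathsf p\|+\|(1_{s>0}-m_\sigma)\mathsf p\|\le CR_1^{1/2}R^{-1/4}.
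\end{equation}
Taking $R_1=R^{1/4}$ we see that
\begin{equation}\label{jxi}
\|(1_{s>0}-j_R)\xi\|+\|(1_{s>0}-m_\sigma)\xi\|\le CR^{-1/8}\qquad
\text{if }\|\hat\xi(y)\|\le\inn{y}^{-1}.
\end{equation}
For a contraction $b$ and for $0\le j\le1$ we also use the standard relations
\begin{equation}\label{Gam}
a\Gamma(b)=(b\otimes\Gamma(b))a,\qquad(1-\Gamma(j))^2\le1-\Gamma(j)\le\dG(1-j).
\end{equation}

The first lemma says that a continuum state of nearly sharp energy contains, with high
probability, a distant or soft photon.

\begin{lemma}\label{escape}
If $u\in\UU_R$ is orthogonal to all eigenvectors of $H$, then $\|\Gamma_Ru\|\le CR^{-1/256}$.
\end{lemma}

\begin{proof}
\underline{Step 1:} The supremum $\delta_R$ of $\|\Gamma_Ru\|$ over these $u$ tends to zero.

Let $u_R$ be a sequence of such vectors with $R\to\infty$. It tends weakly to zero, because a
finite continuous measure is uniformly small on short intervals. Since $\Gamma_R\to1$ strongly,
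$\Gamma_Ru_R$ tends weakly to zero as well. By \eqref{Gam} and Lemma \ref{cloud}(a) the sequence
$a\Gamma_Ru_R$ is tight. So $\Gamma_Ru_R$ is relatively compact by Lemma \ref{tight}, and it
tends to zero in norm.

\smallskip\noindent\underline{Step 2:} If $u\in\UU_R$ and $E$ lies in the associated interval,
then $\|(H-E)\Gamma_Ru\|_{\QQ_*}\le CR^{-1/4}$.

By \eqref{elem}, $\omega j_R\omega^{-1}$ is bounded uniformly in $R$. By interpolation so is
$\omega^{1/2}j_R\omega^{-1/2}$. Hence $\Gamma_R$ is uniformly bounded on $D(\Hf^{1/2})$ and on
$\QQ$. We have
\[
\sqrt2\,[\phi(g),\Gamma_R]=a^*((1-j_R)g)\Gamma_R-\Gamma_Ra((1-j_R)g).
\]
For $g=G_{x_j}$ or $F_{x_j}$, the splitting $1-j_R=(1-m_\sigma^2)+m_\sigma(1-\chi_R)m_\sigma$ and
\eqref{ft} give
\[
\|(1-j_R)g\|_\omega\le C\sigma^{1/2}+C(\sigma R)^{-1/2}\inn{x}\le CR^{-1/4}\inn{x}.
\]
For $v\in\QQ$ the form commutator $\inn{v,H\Gamma_Ru}-\inn{\Gamma_Rv,Hu}$ equals
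\begin{align*}
\sum_j\big\{&\inn{\Pi_jv,[\Pi_j,\Gamma_R]u}-\inn{[\Pi_j,\Gamma_R]v,\Pi_ju}
+\mu\inn{v,{\bf s}_j\cdot[\phi(F_{x_j}),\Gamma_R]u}\big\}\\
&+\inn{m_\sigma av,([s,\chi_R]\otimes\Gamma_R)m_\sigma au}.
\end{align*}
The sum is at most $CR^{-1/4}\|v\|_\QQ\|u\|_{\QQ^1}$. The last term is at most
$C(\sigma R)^{-1}\|v\|_\QQ\|u\|_\QQ$. Since $\|(H-E)u\|\le R^{-3}$, the claim follows.

\smallskip\noindent\underline{Step 3:} Let $u$ be as in the lemma, $w=\Gamma_Ru$ and
$R'=R^{1/16}$. Let $w'$ be the projection of $w$ onto the continuous spectral subspace of $H$
for the interval $[E-R'^{-3}/2,E+R'^{-3}/2]$. Here we use Step 1 and Lemma \ref{cloud}(b) with a
slightly larger $E_0$, so that this interval is allowed for large $R$.

Each of the finitely many relevant eigenvectors $\varphi$ satisfies
$\|(1-\Gamma_R)\varphi\|^2\le CR^{-1/8}$, by Lemma \ref{cloud}(b), \eqref{jxi} and \eqref{Gam}.
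Since $\inn{\varphi,w}=\inn{(\Gamma_R-1)\varphi,u}$, Step 2 gives
\[
\|w-w'\|\le CR^{-1/16}+CR'^3R^{-1/4}\le CR^{-1/16}.
\]
Next, $aw=(m_\sigma\otimes\Gamma_R)\xi$ with $\xi$ as in Lemma \ref{cloud}(a). Using \eqref{jxi}
for both $R$ and $R'$ we find
$\|(1-\Gamma_{R'})w\|^2\le\inn{aw,(1-j_{R'})aw}\le CR'^{-1/8}$. Altogether
\[
\|w\|\le\|\Gamma_{R'}w'\|+CR'^{-1/16}\le\delta_{R'}\|w\|+CR^{-1/256}.
\]
For large $R$ we have $\delta_{R'}\le1/2$, which proves the lemma.
\end{proof}

In the rest of this section we regard $\FF$ as a subspace of the Fock space over $L^2(\R;\kk)$.

\begin{lemma}\label{flux}
Let $g\in\hh$ have compact support in $(0,E_0-\Eg]$, with $\|g\|\le1$. Let $\pm M$ be an
interval which is bounded below, and let $y_\pm=\max(\pm y,0)$. Then
\[
\inn{W_\pm g,\dG(1_M(y))W_\pm g}^{1/2}\le\|1_M\hat g\|+C\|\inn{y_\pm}^{-1}\|_{L^2(M)}.
\]
\end{lemma}

\begin{proof}
We treat the upper sign. Let $\sigma$ be so small that $m_\sigma g=g$. Put
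$u(t)=e^{-itL}W_+g\in\HH_<$ and $\xi_t=m_\sigma\tilde au(t)$. By \eqref{pull2},
$\partial_te^{it(L+\omega)}\xi_t=-ie^{it(L+\omega)}m_\sigma\rho u(t)$. With \eqref{ft} this gives
\[
\|\hat\xi_0(y)\|\le\|\hat\xi_t(y+t)\|+C\int_0^\infty\inn{y+\tau}^{-2}d\tau
\le\|\hat\xi_t(y+t)\|+C\inn{y_+}^{-1}.
\]
As $t\to\infty$, the difference $u(t)-Jg_t$ tends to zero and stays bounded in $D(L)$. So it
tends to zero in $\QQ$, and
\[
\xi_t=g_t\otimes\psi+a^*(g_t)m_\sigma a\psi+i2^{-1/2}m_\sigma G_0\cdot Xu(t)+o(1).
\]
By \eqref{pull}, $(\Hf+1)^{1/2}m_\sigma a\psi\in\hh\otimes\HH$. Since $1_{M+t}\to0$ strongly,
only the first term contributes to $\lim_t\|1_{M+t}\hat\xi_t\|$, and this limit is
$\|1_M\hat g\|$. Passing from $\tilde a$ to $a$ by \eqref{ft}, we obtain the asserted bound for
$\dG(m_\sigma1_Mm_\sigma)$. Now let $\sigma\downarrow0$ in each sector of fixed photon number and
use Fatou's lemma.
\end{proof}

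\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
Take $\Delta_0$ and $\chi_0$ as in Lemma \ref{uniform}, with $\chi_0$ supported in
$(0,E_0-\Eg)$. Let $f=\chi_0e$ and $h=\chi_0e'$ with unit vectors $e,e'\in\kk$. All bounds below
are uniform in $e$, $e'$ and $r\in\Delta_0$. The function $\Phi(z)=\inn{f,P_zSh}$ satisfies
\begin{equation}\label{grad}
2i\eta\,\partial_z\Phi=\inn{W_+f^-,W_-h^+},\qquad
-2i\eta\,\partial_{\bar z}\Phi=\inn{W_+f^+,W_-h^-}.
\end{equation}
We show that both expressions are $O(\eta^\nu)$ for some $\nu>0$.

\smallskip\noindent\underline{Step 1:} By Lemma \ref{uniform}, the second expression is
\[
\inn{Jf^+,Jh^-}+O(\eta^{1/2})=\inn{f^+,h^-}+\inn{a(h^-)\psi,a(f^+)\psi}+O(\eta^{1/2}).
\]
An integration by parts gives $\inn{f^+,h^-}=O(\eta)$. By \eqref{pull},
$\|a(f^+)\psi\|\le C\int\|f^+(s)\|ds=O(\eta^{1/2}\log(2/\eta))$, and likewise for $h^-$. So the
second expression is $O(\eta^{1/2})$.

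\smallskip\noindent\underline{Step 2:} Let $u_1=W_+f^-$, $u_2=W_-h^+$, $R=\eta^{-1/6}$,
$R_1=R^{1/12}$ and $\mathsf p=1_{|y|\le R_1}$. By \eqref{gpm}, the norms of
$1_{y>0}\widehat{f^-}$ and $1_{y<0}\widehat{h^+}$ are $O(\eta^{1/2})$. Lemma \ref{flux} and
\eqref{Gam} therefore give
\begin{gather*}
\|(1-\Gamma(1_{y\le R_1}))u_1\|+\|(1-\Gamma(1_{y\ge-R_1}))u_2\|\le CR_1^{-1/2},\\
\inn{u_1,\dG(\mathsf p)u_1}\le CR_1 .
\end{gather*}
The product of the two projections in the first line is $\Gamma(\mathsf p)$. So with
$u_1'=\Gamma(1_{s>0}\mathsf p)u_1\in\HH$ we have
$\inn{u_1,u_2}=\inn{u_1',u_2}+O(R_1^{-1/2})$. By \eqref{Gam} and \eqref{jp},
\[
\|(1-\Gamma_R)u_1'\|^2\le\|(1_{s>0}-j_R)\mathsf p\|\,\inn{u_1,\dG(\mathsf p)u_1}\le CR^{-1/8}.
\]
It remains to bound $\Gamma_Ru_2$. By the intertwining relation, $u_2$ has the spectral density
$P_z\chi_0^2$ for $L$. Up to an error $O(\eta^{1/4})$ it is therefore supported in a spectral
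interval of length $\eta^{1/2}=R^{-3}$, and it is orthogonal to all eigenvectors. Lemma
\ref{escape} gives $\|\Gamma_Ru_2\|\le CR^{-1/256}$. Thus $\inn{u_1,u_2}=O(\eta^\nu)$.

\smallskip\noindent\underline{Step 3:} By \eqref{grad}, $|\nabla\Phi|\le C\eta^{\nu-1}$. Let
$r,r'\in\Delta_0$ with $|r-r'|\le\eta$, and let $\eta/2\le\eta'\le\eta$. Then Lemma \ref{uniform}
shows that $D=T_\eta(r)-T_{\eta'}(r')$ satisfies $\|D\|\le C\eta^\nu$.

Extend $D$ by zero to $L^2(S^2;\C^3)$ and put $\Lambda=1-\Delta_{S^2}$. Since
$\sum_\lambda\varepsilon\otimes\varepsilon=1-\vartheta\otimes\vartheta$, the matrix kernel of $D$
is smooth on $S^2\times S^2$, and each of its derivatives is $O(\eta^{-1})$. So
$\|\Lambda^nD\Lambda^n\|\le C_n\eta^{-1}$. By Sobolev's inequality and interpolation, for large
$n$ the supremum of the kernel is at most
\[
C\|\Lambda D\Lambda\|\le C\|D\|^{1-1/n}\|\Lambda^nD\Lambda^n\|^{1/n}\le C\eta^{\nu/2}.
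\]
Summing over dyadic values of $\eta$ shows that the kernels of $T_\eta(r)$ converge uniformly,
with error $O(\eta^{\nu/2})$. The choice $\eta=\eta'=|r-r'|$ then gives H\"older continuity.
\end{proof}

\appendix

\section{Regularity with respect to dilations}

We assume Hypothesis \ref{B}. A subscript $\theta$ denotes conjugation by $e^{-i\theta\cA}$.
For one electron, the $C^2$ version of the first lemma is in \cite{FGSi}, and moments of the
photon number of the ground state were bounded in \cite{Hi}.

\begin{lemma}\label{smooth}
For real $f\in C_c^\infty((-\infty,\Sigma))$ the map $\theta\mapsto f(H_\theta)$ is $C^\infty$
in norm. If $f'=1$ near a compact interval $I\subset(-\infty,E_0]$, then
$\inn{u,i[f(H),\cA]u}=q(u)$ for $u\in\ran1_I(H)$.
\end{lemma}

\begin{proof}
The operator $H_\theta$ arises from $H$ by replacing $\Hf$, $G$, $F$ with $e^\theta\Hf$,
$d_\theta G$, $d_\theta F$. For $|\theta|\le1$, the $n$-th $\theta$-derivatives of these coupling
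functions have $\hh_\omega$ norm at most $C\inn{x}^n$. So for each $n$ there is a $d$ such that,
for all $p$, the maps $\Pi_{j,\theta}:\QQ^{p+d}\to\HH^p$ and $H_\theta:\QQ^{p+d}\to\QQ_*^p$ are
$C^n$ in $\theta$. Since $\cA$ commutes with $x$, \eqref{weights} holds for $\RR_\theta(z)$. By
the resolvent identity, after increasing $d$, also $\RR_\theta(z):\QQ_*^{p+d}\to\QQ^p$ is $C^n$,
with bounds polynomial in $|\operatorname{Im}z|^{-1}$. The Helffer--Sj\"ostrand formula shows
that $f(H_\theta)\inn{x}^{-d}$ is $C^n$.

Let $D=\sum_{l=0}^n(-1)^l\binom nlf(H_{l\tau})$. By \eqref{decay},
\[
\|D\|^2\le\|D\inn{x}^{-d}\|\,\|\inn{x}^dD\|\le C|\tau|^n .
\]
By unitarity the same bound holds at every base point $\theta$. A bounded continuous function
whose $n$-th differences are $O(|\tau|^{n/2})$ is $C^l$ for $l<n/2$. This proves the first
claim.

Let $\dot H$ be the form $\partial_\theta H_\theta|_{\theta=0}$. Let $H_I$ and $\dot H_I$ be the
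compressions to $\ran1_I(H)$, which are bounded. The Helffer--Sj\"ostrand formula gives the same
expression for the compression of $\partial_\theta f(H_\theta)|_0$ as for
$\partial_\theta f(H_I+\theta\dot H_I)|_0$. The latter equals $\dot H_I$, because $f'=1$ near
$I$. With $\dot g=s^{1/2}(s^{1/2}g)'$ we have
\[
\inn{u,\dot Hu}=\inn{u,\Hf u}+\sum_j\big\{2\re\inn{\Pi_ju,\phi(\dot G_{x_j})u}
+\mu\inn{u,{\bf s}_j\cdot\phi(\dot F_{x_j})u}\big\}.
\]
Move the creation operators to the left. No commutator term remains, since
$\nabla_j\cdot\dot G_{x_j}=0$ and $\re\inn{G_{x_j},\dot G_{x_j}}=0$. The result is \eqref{q}.
\end{proof}

\begin{lemma}\label{gs}
Under Hypothesis \ref{A}, the vectors $\psi$ and $\Pi_j\psi$ lie in the domain of
$\inn{x}^p\cA^n$ for all $p$ and $n$.
\end{lemma}

\begin{proof}
We first show that for $\Omega>0$ and $p\ge0$,
\begin{equation}\label{neg}
\|\RR(-\Omega)\|_{\HH^p\to\QQ^p}\le C_p(1+\Omega^{-1}).
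\end{equation}
By \eqref{decay}, $\|v\|_\QQ^2\le C(\inn{v,Lv}+\|\inn{x}^{-1}v\|^2)$. For $u=\RR(-\Omega)\varphi$,
the IMS formula gives
$\inn{w_\epsilon u,Lw_\epsilon u}\le\re\inn{w_\epsilon u,w_\epsilon\varphi}
+\||\nabla w_\epsilon|u\|^2$. Hence
$\|u\|_{\QQ^p}\le C(\|\varphi\|_{\HH^p}+\|u\|_{\HH^{p-1}})$, and \eqref{neg} follows by induction
from $\|u\|\le\Omega^{-1}\|\varphi\|$.

The operators $\tilde a(K)$ commute with one another and with
\[
\rho_2(K,K'):=[\tilde a(K'),\rho(K)]=\sum_j(G_{x_j}-G_0)(K)\cdot(G_{x_j}-G_0)(K').
\]
For a finite index set $\mathsf N$ put $\psi_{\mathsf N}=\prod_{i\in\mathsf N}\tilde a(K_i)\psi$
and $\Omega=\sum_{i\in\mathsf N}|k_i|$. We claim that, almost everywhere,
\begin{equation}\label{rec}
\psi_{\mathsf N}=-\RR(-\Omega)\Big(\sum_i\rho(K_i)\psi_{\mathsf N\setminus\{i\}}
+\sum_{i<l}\rho_2(K_i,K_l)\psi_{\mathsf N\setminus\{i,l\}}\Big).
\end{equation}
Indeed, by induction the vectors with smaller index sets lie in every $\QQ^p$, so that
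$\psi_{\mathsf N}\in\HH$ almost everywhere. For $\varphi\in\cC$ and $h_i\in C_c^\infty$, commute
$L$ to the right in $\inn{L\prod_i\tilde a^*(h_i)\varphi,\psi}=0$. This gives the equation for
$(L+\Omega)\psi_{\mathsf N}$ tested against $\varphi$. Since $\cC$ is a core, \eqref{rec} follows.

Write $s_i=|k_i|$. After any number of applications of $s_i\partial_{s_i}$, the operator
$\rho(K_i)$ maps some $\QQ^{p+d}$ to $\HH^p$ with norm $s_i^{1/2}O(\inn{s_i}^{-\infty})$. For
$\rho_2$ there is one such factor for each variable. Since $s_i\le\Omega$, these derivatives
change \eqref{neg} only by powers of $\inn{s_i}$. Also $s_i^{1/2}\Omega^{-1}\le s_i^{-1/2}$. So
\eqref{rec} gives by induction
\[
\Big\|\prod_i(s_i\partial_{s_i})^{n_i}\psi_{\mathsf N}\Big\|_{\QQ^p}
\le C\prod_is_i^{-1/2}\inn{s_i}^{-l}\qquad\text{for all }n_i,p,l .
\]
The same bound holds for $\prod_ia(K_i)\psi$, as one sees by expanding
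$a=\tilde a-i2^{-1/2}G_0\cdot X$. The right side is square integrable.

Let $b$ be the one photon generator of dilations, so that $\cA=\dG(b)$. By the multinomial
formula, $\inn{\psi,\dG(|b|)^{2n}\psi}$ is a finite sum of terms
$\|\prod_i|b_i|^{n_i/2}\prod_ia(K_i)\psi\|_{L^2}^2$, which we have just shown to be finite. Hence
$\psi\in D(\cA^n)$. Since $\cA$ and $x$ commute, $\theta\mapsto e^{-i\theta\cA}\psi$ is smooth in
every $\HH^p$. By the proof of Lemma \ref{smooth}, so is
$e^{-i\theta\cA}\Pi_j\psi=-i\Pi_{j,\theta}\RR_\theta(i)e^{-i\theta\cA}\psi$.
\end{proof}

\section{Tools from Functional Analysis}\label{app:fa}

We call a bounded sequence $(\xi_n)$ in a tensor product $\mathcal X\otimes\mathcal K$ of Hilbert
spaces \emph{tight} if for every $\epsilon>0$ there is a compact operator $B$ on $\mathcal X$ with
$\limsup_n\|((1-B)\otimes1)\xi_n\|\le\epsilon$. It is equivalent to require this with a finite
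rank projection and with the supremum over $n$. If $B_l\to B$ strongly on $\mathcal X$, then
$B_l\otimes1$ converges uniformly on a tight sequence. Tightness is therefore preserved by
strongly convergent operators in the first factor. It is also preserved by contractions in the
second factor and by adding null sequences. For $\mathcal K=\C$ it means relative compactness.

\begin{lemma}\label{tight}
Let $w_n\in\HH\otimes\mathcal K$. Suppose that $(-\Delta+x^2)^{1/2}w_n$ is bounded and that $(aw_n)$
is tight in $\hh\otimes(\HH\otimes\mathcal K)$. Then $(w_n)$ is tight.
\end{lemma}

\begin{proof}
Let $Q=1_{-\Delta+x^2\le l}$, and let $B$ be a finite rank projection in $\hh$. The projection
$\Theta=Q\otimes\Gamma(B)1_{\dG(1)\le l}$ has finite rank, and
$1-\Theta\le l^{-1}(-\Delta+x^2)+l^{-1}\dG(1)+\dG(1-B)$. Hence
$\|(1-\Theta)w_n\|^2\le C/l+\|(1-B)aw_n\|^2$.
\end{proof}

Finally we state the three classical results which were used above.

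\begin{theorem}\label{classical}
\begin{itemize}
\item[(a)] (Pearson, see \cite[Section 6.2]{Ya}.) Let $H_1,H_2$ be self-adjoint operators in two
Hilbert spaces, and let $J$ be bounded. If $H_1$ is absolutely continuous and $H_2J-JH_1$ is of
trace class, then $e^{itH_2}Je^{-itH_1}$ converges strongly as $t\to\pm\infty$.
\item[(b)] (Birman and Entina, see \cite[Section 6.1]{Ya}.) If $L$ is self-adjoint and $Z$ is
Hilbert--Schmidt, then $Z^*(L-r-i\eta)^{-1}Z$ converges in Hilbert--Schmidt norm as
$\eta\downarrow0$, for almost every $r$.
\item[(c)] (Jensen, Mourre and Perry \cite{JMP}.) Let $B$ and $\cA$ be self-adjoint, with $B$
bounded and $\theta\mapsto e^{-i\theta\cA}Be^{i\theta\cA}$ smooth in norm. Suppose that
$1_I(B)i[B,\cA]1_I(B)\ge c_01_I(B)$ for an open interval $I$ and some $c_0>0$. Then for
$\alpha>n+1/2$ the operators $\inn{\cA}^{-\alpha}(B-E\mp i\eta)^{-1}\inn{\cA}^{-\alpha}$ converge
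in norm as $\eta\downarrow0$, locally uniformly on $I$, and the limits are $C^n$ in $E$.
\end{itemize}
\end{theorem}

\end{document}
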